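\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Gaussian eigenfunctions of periodic elliptic operators\\ and uniform null controllability in homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth, real, periodic, uniformly elliptic operator $-\dv(A\nabla)$ on $\R^3$ with an eigenfunction that is periodic in one variable and has Gaussian decay in the other two. In particular, a smooth periodic waveguide can have an eigenvalue. We then answer, on the torus $\T^d$, the question of the uniform null controllability of the heat equation with rapidly oscillating coefficients $A(Nx)$. It holds in any time and from any open set if $d\le2$ or if $A$ is scalar, and it can fail in small time in every dimension $d\ge3$. The eigenfunction is obtained by gluing Fourier components of a Grushin-type operator. As for the Grushin equation, the obstruction to controllability comes from a Gaussian decay of the same order as the dissipation.
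\end{abstract}

\section{Introduction}

\subsection{Main results}

Let $\T=\R/\Z$, and let $\mathcal A_d$ be the set of $C^\infty$ maps from $\T^d$ to the real symmetric positive definite $d\times d$ matrices. Given $A\in\mathcal A_d$, a nonempty open set $\omega\subset\T^d$ and an integer $N\ge1$, we study the control system
\begin{equation}\label{control}
\partial_t f-\dv\big(A(Nx)\nabla f\big)=u(t,x)1_\omega(x),\qquad (t,x)\in(0,T)\times\T^d .
\end{equation}
For each $N$ it is null controllable in any time \cite{FI,LR}. The question is whether the controls stay bounded when the period $1/N$ tends to zero.

\begin{Def}[Uniform null controllability]
System \eqref{control} is \emph{uniformly null controllable in time $T$} if there is $C>0$ such that, for all $N\ge1$ and $f_0\in L^2(\T^d)$, some control $u$ with $\|u\|_{L^2((0,T)\times\omega)}\le C\|f_0\|_{L^2(\T^d)}$ steers the solution from $f(0)=f_0$ to $f(T)=0$.
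\end{Def}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item Let $A\in\mathcal A_d$. Assume that $d\le2$, or that $A=a(x)\,\mathrm{Id}$. Then \eqref{control} is uniformly null controllable in any time $T>0$, for every $\omega$.
\item For every $d\ge3$ there are $A\in\mathcal A_d$ and $c_*>0$ with the following property. If $\dist((x_1,x_2),\Z^2)\ge\delta>0$ on $\omega$ and $T<c_*\delta^2$, then \eqref{control} is not uniformly null controllable in time $T$.
\end{enumerate}
\end{thm}

Let $H_N=-\dv(A(Nx)\nabla)$, a nonnegative selfadjoint operator on $L^2(\T^d)$. We write $\|\cdot\|$ and $\|\cdot\|_\omega$ for the norms of $L^2(\T^d)$ and $L^2(\omega)$.

\begin{Def}[Observability constant]
$K_N(T,\omega)$ is the best constant in
$$\|e^{-TH_N}g_0\|^2\le K_N(T,\omega)\int_0^T\|e^{-tH_N}g_0\|_\omega^2\,dt\qquad\forall g_0\in L^2(\T^d).$$
\end{Def}

By the usual duality, uniform null controllability in time $T$ means that $\sup_NK_N(T,\omega)<\infty$. Since $K_N$ is nonincreasing in $T$, Theorem~\ref{thm:main} follows from the next statement.

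\begin{thm}\label{thm:obs}
\begin{enumerate}
\item If $d\le2$ or $A=a(x)\,\mathrm{Id}$, there is $C=C(A,\omega)$ such that $K_N(T,\omega)\le e^{C/T^2}$ for all $N\ge1$ and $T\in(0,1]$.
\item For every $d\ge3$ there are $A\in\mathcal A_d$ and $c,\lambda>0$ such that, whenever $\dist((x_1,x_2),\Z^2)\ge\delta>0$ on $\omega$,
$$\liminf_{N\to\infty}N^{-2}\log K_N(T,\omega)\ge2(c\delta^2-\lambda T)\qquad\forall T>0 .$$
\end{enumerate}
\end{thm}

The second statement rests on the following spectral result, which is the core of the paper.

\begin{thm}\label{thm:gauss}
There are $A\in\mathcal A_3$, constants $\lambda,c,C>0$ and two nonzero smooth real solutions $V_1,V_2$ of
$$-\dv(A\nabla V)=\lambda V\quad\text{in }\R^3$$
such that
\begin{itemize}
\item $V_1$ is $1$-periodic in $x_2$ and $x_3$, and $|V_1(x)|\le Ce^{-cx_1^2}$;
\item $V_2$ is $1$-periodic in $x_3$, and $|V_2(x)|\le Ce^{-c(x_1^2+x_2^2)}$.
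\end{itemize}
\end{thm}

\begin{Cor}\label{cor:wave}
\begin{enumerate}
\item For every $d\ge3$ there is $A\in\mathcal A_d$ such that $-\dv(A\nabla)$ has an eigenvalue in $L^2(\R\times\T^{d-1})$ and in $L^2(\R^2\times\T^{d-2})$.
\item For the matrix of Theorem~\ref{thm:gauss}, $\lambda$ is a Bloch eigenvalue for every quasimomentum $(\kappa_1,\kappa_2,0)$. Thus the Fermi surface contains a plane.
\item There are a smooth bounded domain $G\subset\R^3$ and a real symmetric positive definite matrix field $A$, smooth on $\R\times\overline G$ and periodic in the first variable, such that the Dirichlet and the Neumann realizations of $-\dv(A\nabla)$ in the straight tube $\R\times G$ both have an eigenvalue.
\end{enumerate}
\end{Cor}

\subsection{Motivation and bibliographical comments}

\subsubsection{Absolute continuity for periodic operators}

It is a long-standing conjecture that scalar second order elliptic operators with smooth periodic coefficients have no eigenvalues. The question is asked both in the whole space and in waveguides; see the survey \cite{Ku}. For a constant principal part, absence of eigenvalues was proved by Thomas \cite{Th} and, with a magnetic potential, by Sobolev \cite{So}; cylinders are treated in \cite{KF}. For a variable principal part it is known in the plane \cite{Mor}, in planar waveguides \cite{SS}, and in higher dimension under a reflection symmetry \cite{Fr1,Fr2}.

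The counterexamples that we know lie outside this framework. Filonov's operator \cite{Fil} has coefficients that are H\"older but not Lipschitz continuous, and it violates unique continuation. The examples of \cite{KOS} live on coverings of nontrivial circle bundles. The flat bands of twisted bilayer graphene \cite{TKV,BEWZ} concern systems.

Corollary~\ref{cor:wave} disproves the conjecture for waveguides, with real $C^\infty$ coefficients and no lower order term. On the cylinder $\R\times\T^{d-1}$ this happens as soon as $d=3$, the first dimension not covered by the two-dimensional theory. We do not settle the conjecture in the whole space $\R^d$, because $V_2$ does not decay in $x_3$.

\subsubsection{Null controllability and homogenization}

L\'opez and Zuazua \cite{LZ} proved uniform null controllability for the one-dimensional heat equation with a rapidly oscillating periodic density. In one dimension this also follows from later results for bounded measurable coefficients \cite{AE}. The extension to several dimensions was left open; see \cite{LZ,Zu}. Tebou \cite{Te} obtained a multidimensional result at the price of an additional control, which vanishes in the limit. The three-ball inequality of Armstrong, Kuusi and Smart \cite{AKS} holds for general periodic coefficients, but only up to an exponentially small remainder.

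To our knowledge, Theorem~\ref{thm:main} gives the first counterexample, and the first positive result for \eqref{control} in several dimensions with an arbitrary control region. It shows that a counterexample requires both anisotropy and $d\ge3$.

\subsubsection{The Grushin equation and the origin of the method}

Beauchard, Cannarsa and Guglielmi \cite{BCG} analysed $\partial_t-\partial_x^2-|x|^{2\gamma}\partial_y^2$ one Fourier component at a time, comparing the dissipation of each component with the cost of observing it. For $\gamma=1$ the $n$th component behaves like $e^{-nt}e^{-nx^2/2}$, up to a normalization of $n$. The two exponents have the same order, and this forces a positive minimal time. We show that this mechanism occurs for uniformly elliptic periodic operators, with $N^2$ in the role of $n$. Our building blocks are Fourier components of an operator $\partial_x^2+(\partial_y+p(x)\partial_s)^2+\partial_s^2$, and our positive result uses the same comparison in the regime where dissipation wins.

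Two other known ideas enter the construction. Passing from one Fourier mode to the next, and cutting a mode off where it is dominated, goes back to Pli\'s \cite{Pl} and K.~Miller \cite{MiK}, whose coefficients are not periodic. Multiplying one solution by holomorphic functions is the classical way of producing flat bands in magnetic problems \cite{DN,TKV}; in geometric terms it uses a harmonic morphism \cite{Fu}. What is new is a way of cutting off modes that preserves the holomorphic multipliers and keeps the operator real and scalar. This is what makes the coefficients periodic.

The positive result follows the Lebeau--Robbiano strategy \cite{LR}, in the telescoping form of L.~Miller \cite{MiL}. As in \cite{LZ}, low and high frequencies are treated separately.

\subsection{Structure of the article}

Section~\ref{sec:gauss} contains the proof of Theorem~\ref{thm:gauss} and of its corollary. In Subsection~\ref{sub:id} we establish two identities. In Subsections~\ref{sub:fourier} and~\ref{sub:coef} we build first a solution and then the equation that it solves, and Subsection~\ref{sub:end} brings this equation to the required form. Section~\ref{sec:obs} proves Theorem~\ref{thm:obs}, the positive statement in Subsections~\ref{sub:low}--\ref{sub:pos} and the negative one in Subsection~\ref{sub:neg}. Section~\ref{sec:ccl} lists open problems.

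\section{Proof of Theorem \ref{thm:gauss}}\label{sec:gauss}

\subsection{Strategy of the proof}\label{sub:id}

In this section the points of $\R^3$ are written $(x,y,s)$, and $\zeta=x+iy$. A function is called \emph{periodic} if it has period $2$ in $x$ and period $2\pi$ in $y$ and in $s$. The main step is the following result.

\begin{Prop}\label{prop:core}
There are a smooth periodic real symmetric positive definite matrix field $B$, a smooth periodic real function $W$, and a nonzero smooth complex function $\sigma$, $2\pi$-periodic in $y$ and $s$, such that $|\sigma|\le Ce^{-x^2/2}$ and
\begin{equation}\label{core}
\dv\big(B\nabla(h(\zeta)\sigma)\big)+W\,h(\zeta)\sigma=0\qquad\text{for every entire function }h .
\end{equation}
\end{Prop}

We look for $B$ in a special form. Given a smooth complex function $a=a_1+ia_2$ and a smooth function $\mu>0$, set
\begin{equation}\label{defB}
X_1=\partial_x+a_1\partial_s,\quad X_2=\partial_y+a_2\partial_s,\quad
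B=X_1\otimes X_1+X_2\otimes X_2+\mu\,\partial_s\otimes\partial_s .
\end{equation}
This matrix is real, symmetric and positive definite. We also set
$$Z=X_1+iX_2=\partial_x+i\partial_y+a\partial_s,\qquad \ell=X_1a_2-X_2a_1,$$
so that $[X_1,X_2]=\ell\,\partial_s$. For a complex function $\sigma$ we write
$$R=|\sigma|^2,\qquad J=\im(\bar\sigma\,\partial_s\sigma).$$

\begin{Lem}\label{lem:id}
Assume that, on some open set,
\begin{equation}\label{transport}
2Z\sigma+(\partial_sa)\sigma=0 .
\end{equation}
Then, on that set and for every entire function $h$,
\begin{gather}
\dv\big(B\nabla(h(\zeta)\sigma)\big)=h(\zeta)\dv(B\nabla\sigma),\label{id1}\\
\im\big(\bar\sigma\dv(B\nabla\sigma)\big)=\partial_s\big(\mu J-\tfrac12\ell R\big).\label{id2}
\end{gather}
\end{Lem}

\noindent\textbf{Proof:} We have $B\nabla\zeta=Z$, $Z\zeta=0$ and $\dv Z=\partial_sa$. Hence
$$\dv\big(B\nabla(h\sigma)\big)=h\dv(B\nabla\sigma)+h'\big(2Z\sigma+(\partial_sa)\sigma\big),$$
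which gives \eqref{id1}.

Put $j_k=\im(\bar\sigma X_k\sigma)$ for $k=1,2$. Since $B$ is real and symmetric,
$$\im\big(\bar\sigma\dv(B\nabla\sigma)\big)=\dv(j_1X_1+j_2X_2)+\partial_s(\mu J).$$
For a vector field $X$, let $\mathcal L_X\phi=\dv(\phi X)$. This is the Lie derivative of densities, so $[\mathcal L_{X_1},\mathcal L_{X_2}]=\mathcal L_{[X_1,X_2]}$. Multiply \eqref{transport} by $\bar\sigma$, and use $2\bar\sigma X_k\sigma=X_kR+2ij_k$ and $\dv X_k=\partial_sa_k$. The real and imaginary parts read
$$2j_2=\mathcal L_{X_1}R,\qquad 2j_1=-\mathcal L_{X_2}R .$$
Therefore $2\dv(j_1X_1+j_2X_2)=-[\mathcal L_{X_1},\mathcal L_{X_2}]R=-\partial_s(\ell R)$, and \eqref{id2} follows. $\Box$
\medskip

The plan is to choose $\sigma$ first. Then \eqref{transport} determines $a$, identity \eqref{id2} tells us how to choose $\mu$, and $W=-\dv(B\nabla\sigma)/\sigma$ is real. This works where $\sigma\ne0$ and $J>0$. In the remaining region, $\sigma$ will be an exact solution of a Grushin-type equation.

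\subsection{Fourier components}\label{sub:fourier}

Fix a smooth real $2$-periodic function $P$ such that
\begin{equation}\label{defP}
P\big(j+\tfrac12+r\big)=20(-1)^jr+\tfrac32r^2\qquad\text{for } j\in\Z,\ |r|\le\tfrac14,
\end{equation}
and let $p=P'$. Let $k_j=1$ for even $j$ and $k_j=2$ for odd $j$, and define
$$\sigma_j=\exp\Big(-j\zeta+\frac{j^2}2+k_j\big(is+P(x)\big)\Big),\qquad j\in\Z .$$
Direct computation gives
\begin{gather}
\partial_x\sigma_j=(k_jp-j)\sigma_j,\qquad(\partial_y+p\,\partial_s)\sigma_j=i(k_jp-j)\sigma_j,\label{first}\\
\big(\partial_x^2+(\partial_y+p\,\partial_s)^2+\partial_s^2\big)\sigma_j=(k_jp'-k_j^2)\sigma_j .\label{second}
\end{gather}
On the intervals of \eqref{defP} we have $p'=3$. There the factor $k_jp'-k_j^2$ equals $2$ for both values of $k_j$, so all the $\sigma_j$ solve the same equation.

Choose $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $[-\frac58,\frac58]$ and $\chi=0$ outside $(-\frac34,\frac34)$, and set
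$$\sigma=\sum_{j\in\Z}\chi(x-j)\,\sigma_j .$$
We cover $\R^3$ by the two open sets
$$\mathcal E=\Big\{\dist\big(x,\Z+\tfrac12\big)<\tfrac18\Big\},\qquad
\mathcal O=\Big\{\dist\big(x,\Z+\tfrac12\big)>\tfrac1{16}\Big\}.$$
On the component of $\mathcal E$ around $x=j+\frac12$ we have $\sigma=\sigma_j+\sigma_{j+1}$.

\begin{Lem}\label{lem:sigma}
The function $\sigma$ is $2\pi$-periodic in $y$ and $s$, satisfies $|\sigma|\le Ce^{-x^2/2}$, and
\begin{equation}\label{quasi}
\sigma(x+2,y,s)=e^{-2\zeta-2}\,\sigma(x,y,s).
\end{equation}
Moreover $J>0$, and in particular $\sigma\ne0$, on $\overline{\mathcal O}$.
\end{Lem}

\noindent\textbf{Proof:} The bound follows from $|\sigma_j|=\exp\big(\frac{(x-j)^2}2-\frac{x^2}2+k_jP(x)\big)$. Relation \eqref{quasi} follows from $\sigma_{j+2}(x+2,y,s)=e^{-2\zeta-2}\sigma_j(x,y,s)$.

Write $\sigma=\sigma^{(1)}+\sigma^{(2)}$, where $\sigma^{(k)}$ collects the terms with $k_j=k$. Then
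\begin{equation}\label{J}
\begin{aligned}
J&=|\sigma^{(1)}|^2+2|\sigma^{(2)}|^2+3\re\big(\overline{\sigma^{(1)}}\sigma^{(2)}\big)\\
&\ge\big(|\sigma^{(1)}|-|\sigma^{(2)}|\big)\big(|\sigma^{(1)}|-2|\sigma^{(2)}|\big).
\end{aligned}
\end{equation}
So $J>0$ as soon as one of the two terms is nonzero and at least $e$ times the other in modulus.

Let $x=j+\frac12+r$ with $\frac1{16}\le|r|\le\frac12$. If $|r|\ge\frac14$, exactly one term is present in $\sigma$. If $|r|\le\frac14$, then
$$\log|\sigma_{j+1}/\sigma_j|=-r+(-1)^jP(x)=19r+\tfrac32(-1)^jr^2 .$$
This number has the sign of $r$, and its modulus is at least $(19-\frac38)/16>1$. The cutoff in front of the larger term equals $1$ and the other one is at most $1$. Hence $J>0$. $\Box$

\subsection{Construction of the coefficients}\label{sub:coef}

\noindent\textbf{Proof of Proposition \ref{prop:core}:}

\emph{First step: the coefficient $a$.} The function $\sigma^2$ is a trigonometric polynomial in $s$ whose frequencies belong to $\{2,3,4\}$. Let $F$ be its primitive in $s$ with mean value zero. Define
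$$a=ip(x)\quad\text{on }\mathcal E,\qquad\quad a=-\frac{(\partial_x+i\partial_y)F}{\sigma^2}\quad\text{on }\mathcal O .$$
These definitions agree on $\mathcal E\cap\mathcal O$. Indeed, by \eqref{first}, the field $Z_0=\partial_x+i\partial_y+ip\,\partial_s$ annihilates every $\sigma_j$, hence every product $\sigma_j\sigma_{j'}$. On each component of $\mathcal E$, the function $F$ is a linear combination of such products with constant coefficients. So $Z_0F=0$, that is, $(\partial_x+i\partial_y)F=-ip\,\sigma^2$. Thus $a$ is smooth on $\R^3$.

By \eqref{quasi}, the translation $x\mapsto x+2$ multiplies $F$ and $\sigma^2$ by the same holomorphic function of $\zeta$. Hence $a$ is periodic, and so is $\ell$.

Equation \eqref{transport} holds on $\mathcal E$, where $Z=Z_0$ and $\partial_sa=0$. On $\mathcal O$ we have $\partial_s(a\sigma^2)=-(\partial_x+i\partial_y)\sigma^2$, and this is \eqref{transport} multiplied by $\sigma\neq0$.
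\smallskip

\emph{Second step: the coefficient $\mu$.} Let $\langle R\rangle>0$ be the mean value of $R$ with respect to $s$. By Lemma~\ref{lem:sigma}, the functions $R/J$ and $\langle R\rangle/J$ are smooth, positive and periodic on $\overline{\mathcal O}$. By compactness, for a large constant $K$,
$$\mu_1:=\frac{\frac12\ell R+K\langle R\rangle}{J}>0\quad\text{on }\overline{\mathcal O}.$$
The quantity $\mu_1J-\frac12\ell R=K\langle R\rangle$ does not depend on $s$. On $\mathcal E$ we have $\ell=p'=3$, and the equality in \eqref{J} shows that
$$J-\tfrac12\ell R=\tfrac12\big(|\sigma^{(2)}|^2-|\sigma^{(1)}|^2\big)$$
does not depend on $s$ either.

Choose a smooth $1$-periodic function $\vartheta=\vartheta(x)$ with values in $[0,1]$, supported in $\mathcal O$ and equal to $1$ near the complement of $\mathcal E$. Set
$$\mu=1-\vartheta+\vartheta\mu_1 .$$
Then $\mu$ is smooth, positive and periodic, and
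\begin{equation}\label{flux}
\partial_s\big(\mu J-\tfrac12\ell R\big)=0\quad\text{on }\R^3 .
\end{equation}
We define $B$ by \eqref{defB}.
\smallskip

\emph{Third step: the potential $W$.} On $\mathcal O$, set $W=-\dv(B\nabla\sigma)/\sigma$. This function is real by \eqref{id2} and \eqref{flux}. It is periodic by \eqref{quasi} and \eqref{id1}.

On the open set $\mathcal E\setminus\operatorname{supp}\vartheta$, which contains the complement of $\mathcal O$, we have $a=ip$ and $\mu=1$. There \eqref{second} gives $\dv(B\nabla\sigma)=2\sigma$, and we set $W=-2$. The two definitions agree on the overlap.

So $W$ is smooth, real and periodic, and $\dv(B\nabla\sigma)+W\sigma=0$ on $\R^3$. Identity \eqref{id1} now gives \eqref{core}. $\Box$

\subsection{End of the proof of Theorem \ref{thm:gauss}}\label{sub:end}

We apply Proposition~\ref{prop:core} with $h=1$ and with $h=e^{\zeta^2/4}$. The solutions $U_1=\sigma$ and $U_2=e^{\zeta^2/4}\sigma$ satisfy
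$$|U_1|\le Ce^{-x^2/2},\qquad|U_2|\le Ce^{-(x^2+y^2)/4}.$$
Both are periodic in $s$, and $U_1$ is also periodic in $y$. By interior elliptic estimates, their derivatives have Gaussian decay too. It remains to remove the potential.

Let $\psi>0$ be the principal periodic eigenfunction of $-\dv(B\nabla)-W$, and call $-\lambda$ its eigenvalue. We normalize $\psi^2$ to have mean value $1$. The functions $v_k=U_k/\psi$ solve
$$-\dv(\psi^2B\nabla v_k)=\lambda\psi^2v_k .$$
Multiply the equation for $v_1$ by $\bar v_1$ and integrate over $\R\times(0,2\pi)^2$. Since $v_1$ is not constant, we get $\lambda>0$.

By Moser's theorem \cite{Mos}, any smooth positive density of mean value $1$ on a torus is the Jacobian of a diffeomorphism isotopic to the identity. So there is a diffeomorphism $\Theta$ of $\R^3$ with $\Theta-\mathrm{id}$ periodic and $\det D\Theta=\psi^2$. The functions $v_k\circ\Theta^{-1}$ solve
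$$-\dv(\tilde A\nabla v)=\lambda v,\qquad \tilde A=\big(D\Theta\,B\,D\Theta^{T}\big)\circ\Theta^{-1}.$$
They keep their periodicity properties. They also keep their Gaussian decay, with other constants, because $\Theta-\mathrm{id}$ is bounded. Finally we set $(x,y,s)=(2x_1,2\pi x_2,2\pi x_3)$ and take a nonzero real or imaginary part of each solution. $\Box$
\medskip

\noindent\textbf{Proof of Corollary \ref{cor:wave}:} For the first statement, complete $A$ by an identity block and regard $V_1,V_2$ as independent of $x_4,\dots,x_d$.

For the second, write $x'=(x_1,x_2)$ and consider
$$\sum_{m\in\Z^2}e^{-i\kappa\cdot m}V_2(x'+m,x_3),\qquad\kappa\in\R^2 .$$
This is a Bloch solution with quasimomentum $(\kappa,0)$. It is analytic in $\kappa$ and not identically zero, so it is nonzero for a dense set of $\kappa$. Bloch eigenvalues are continuous in the quasimomentum, and the claim follows.

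For the third, consider $-\dv(A\nabla)-\partial_w^2$ on $\R\times\T^2\times(\frac12,1)$. It has the Dirichlet eigenfunction $V_1\sin(2\pi w)$ and the Neumann eigenfunction $V_1$. Define $\varrho>0$ by $\varrho^2/2=2+\sqrt{2w}\cos2\pi x_3$. The map
$$(x_2,x_3,w)\mapsto\big(\varrho\cos2\pi x_2,\ \varrho\sin2\pi x_2,\ \sqrt{2w}\sin2\pi x_3\big)$$
embeds $\T^2\times[\frac12,1]$ into $\R^3$ with constant Jacobian, so it preserves the divergence form. We take for $G$ the interior of its image. $\Box$

\section{Proof of Theorem \ref{thm:obs}}\label{sec:obs}

Let $E_N(\Lambda)$ be the complex span of the eigenfunctions of $H_N$ with eigenvalue at most $\Lambda$. In this section, constants may depend on $A$ and $\omega$ but never on $N$ or $\Lambda$. The positive statement follows from the next estimate, in which the cost $\Lambda^{2/3}$ is of lower order than the dissipation rate $\Lambda$.

\begin{Prop}\label{prop:cost}
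Assume that $d\le2$ or that $A$ is scalar. There is $C_0>0$ such that, for all $N\ge1$, $\Lambda\ge1$ and $v\in E_N(\Lambda)$,
\begin{equation}\label{cost}
\|v\|^2\le e^{C_0\Lambda^{2/3}}\int_0^{\Lambda^{-1/3}}\|e^{-tH_N}v\|_\omega^2\,dt .
\end{equation}
\end{Prop}

We prove it for $\Lambda\le c_0N^2$ in Subsection~\ref{sub:low}, and for $\Lambda>c_0N^2$ in Subsection~\ref{sub:high}.

\subsection{Fourier decomposition and low frequencies}\label{sub:low}

\begin{Lem}\label{lem:sample}
Let $I\subset\T$ be an open arc of length $l\le\frac12$. There is $C=C(l)$ such that, for all integers $n\ge1$ and $N\ge(4n+2)/l$, all $y\in\R$ and all trigonometric polynomials $q$ of degree at most $n$,
$$\int_\T|q|^2\le\frac{C^n}N\sum_{x\in I\cap(y+\Z)/N}|q(x)|^2 .$$
\end{Lem}

\noindent\textbf{Proof:} Let $m=\lfloor lN/(4n+2)\rfloor\ge1$. The arc contains at least $lN-1\ge m(2n+1)$ consecutive grid points. So it contains $m$ disjoint progressions of $2n+1$ points with step $\eta=m/N\ge l/(8n+4)$.

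Up to a factor of modulus one, $q$ is a polynomial of degree at most $2n$ in $e^{2\pi ix}$. We interpolate it at the points of one progression. The nodes of indices $j$ and $j'$ are at distance at least $4\eta|j-j'|$ on the unit circle. On that circle the Lagrange basis polynomials are therefore bounded by
$$\frac{2^{2n}}{(4\eta)^{2n}\,j!\,(2n-j)!}\le\frac{\eta^{-2n}}{(2n)!}\le\Big(\frac{6e}l\Big)^{2n}.$$
Hence $\sup|q|^2$ is at most $C^n$ times the sum of $|q|^2$ over the progression. We conclude by averaging over the $m$ progressions, since $1/m\le(8n+4)/(lN)$. $\Box$

\begin{Lem}\label{lem:low}
For every $A\in\mathcal A_d$ there are $c_0,C>0$ such that
$$\|v\|\le e^{C\sqrt\Lambda}\|v\|_\omega\qquad\text{for }1\le\Lambda\le c_0N^2,\ v\in E_N(\Lambda).$$
\end{Lem}

\noindent\textbf{Proof:} The space $L^2(\T^d)$ is the orthogonal sum of the subspaces
$$\{e^{2\pi ik\cdot x}\phi(Nx):\phi\in L^2(\T^d)\},\qquad k\in\Z^d\cap(-N/2,N/2]^d .$$
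On the $k$th subspace, $H_N$ acts on $\phi$ as $N^2H(\kappa)$, where $\kappa=2\pi k/N$ and $H(\kappa)=-(\nabla+i\kappa)\cdot A(\nabla+i\kappa)$.

Let $\alpha>0$ satisfy $A\ge\alpha\,\mathrm{Id}$. By the min-max principle, the first eigenvalue of $H(\kappa)$ lies between $\alpha|\kappa|^2$ and $C|\kappa|^2$, and the second one is at least $\alpha\pi^2$. Let $\phi_\kappa$ be a normalized first eigenfunction. Then $\|\nabla\phi_\kappa\|\le C|\kappa|$, and $\phi_\kappa$ is bounded in $C^1$ by elliptic regularity. So there is $\kappa_0>0$ such that $|\phi_\kappa|\ge\frac12$ everywhere when $|\kappa|\le\kappa_0$.

Take $c_0<\alpha\min(\pi^2,\kappa_0^2)$ and $n=\lceil\sqrt{\Lambda/\alpha}\,\rceil$. Every $v\in E_N(\Lambda)$ can be written
$$v(x)=\sum_k b_k\,e^{2\pi ik\cdot x}\phi_{2\pi k/N}(Nx),\qquad\|v\|^2=\sum_k|b_k|^2,$$
where only indices with $|k|\le n$ and $|2\pi k/N|\le\kappa_0$ occur. For $y\in[0,1)^d$, let
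$$q_y(x)=\sum_kb_k\,\phi_{2\pi k/N}(y)\,e^{2\pi ik\cdot x}.$$
Then $\|q_y\|^2\ge\frac14\|v\|^2$, and $q_y=v$ on the grid $(y+\Z^d)/N$.

Fix a cube $Q\subset\omega$ of side $l\le\frac12$. Since $4n+2\le C\sqrt\Lambda\le C\sqrt{c_0}\,N$, we have $N\ge(4n+2)/l$ if $c_0$ is small enough. Applying Lemma~\ref{lem:sample} in each variable, we get
$$\tfrac14\|v\|^2\le C^{dn}N^{-d}\sum_{x\in Q\cap(y+\Z^d)/N}|v(x)|^2 .$$
The integral of the right-hand side over $y\in[0,1)^d$ equals $C^{dn}\int_Q|v|^2$. $\Box$
\medskip

For $v\in E_N(\Lambda)$ and $t\le\Lambda^{-1/3}$ we have $\|v\|\le e^{\Lambda^{2/3}}\|e^{-tH_N}v\|$. We apply Lemma~\ref{lem:low} to $e^{-tH_N}v$ and integrate in $t$. This proves \eqref{cost} for $\Lambda\le c_0N^2$.

\subsection{High frequencies}\label{sub:high}

We use the standard global elliptic Carleman estimate \cite{FI,LLR}. Let $M$ be a constant positive definite matrix and $\omega_0\subset\T^d$ a nonempty open set. Then there are $\varphi\in C^\infty(\T^d;\R)$ and $C,\tau_0>0$ such that, for all $\tau\ge\tau_0$ and $w\in C^\infty(\T^d)$,
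\begin{equation}\label{carleman}
\tau^{3/2}\|e^{\tau\varphi}w\|\le C\|e^{\tau\varphi}\dv(M\nabla w)\|+C\tau^{3/2}\|e^{\tau\varphi}w\|_{\omega_0}.
\end{equation}
Assume that $\Lambda>c_0N^2$ and $\Lambda\ge1$. Let $v\in E_N(\Lambda)$ and put $\nu=\Lambda^{2/3}$.
\smallskip

\emph{First step: reduction to a constant principal part.} There are a diffeomorphism $\Phi$ of $\R^d$ with $\Phi-\mathrm{id}$ periodic, a constant positive definite matrix $M$ and a smooth periodic function $b>0$ such that
$$\frac{D\Phi\,A\,D\Phi^T}{\det D\Phi}=(b\circ\Phi)^2M .$$
If $A$ is scalar, which includes $d=1$, take $\Phi=\mathrm{id}$. If $d=2$, the uniformization theorem for the metric $A^{-1}$ on $\T^2$ gives a diffeomorphism $\Psi$ of $\R^2$ and an invertible matrix $L$ such that $\Psi-L$ is periodic and $D\Psi\,A\,D\Psi^T$ is scalar. Then take $\Phi=L^{-1}\Psi$. This is the only place where the hypothesis on $A$ is used.

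The maps $\Phi_N(x)=\Phi(Nx)/N$ are diffeomorphisms of $\T^d$, with Jacobians bounded above and below uniformly in $N$. Set
$$S_Nv=b(N\cdot)\,\big(v\circ\Phi_N^{-1}\big).$$
Then $\|S_Nv\|$ and $\|v\|$ are uniformly equivalent. The identity
$$\dv(b^2M\nabla w)=b\dv(M\nabla(bw))-bw\dv(M\nabla b),$$
applied with $b(N\cdot)$ in place of $b$, yields the pointwise bound
\begin{equation}\label{pointwise}
|\dv(M\nabla S_Nv)|\le C\big(N^2|S_Nv|+|S_NH_Nv|\big).
\end{equation}
Since $\Phi_N\to\mathrm{id}$ uniformly, there is a finite family of balls such that each set $\Phi_N(\omega)$ contains one of them. We call that ball $\omega_0$. Then \eqref{carleman} holds with constants and with a bound on $\varphi$ that are independent of $N$.
\smallskip

\emph{Second step: observation of the powers of $H_N$.} Let $w_k=S_NH_N^kv$ and $\tau=K_1\nu$. We apply \eqref{carleman} to $w_k$, and use \eqref{pointwise} and $N^2\le\Lambda/c_0$. Since $\tau^{3/2}=K_1^{3/2}\Lambda$, for a large fixed constant $K_1$ we obtain
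$$\|e^{\tau\varphi}w_k\|\le\frac1{2\Lambda}\|e^{\tau\varphi}w_{k+1}\|+C\|e^{\tau\varphi}w_k\|_{\omega_0}.$$
We iterate $n$ times and use $\|H_N^nv\|\le\Lambda^n\|v\|$. For some $C_1\ge1$ independent of $n$, this gives
$$\|v\|\le e^{C_1\nu}\Big(2^{-n}\|v\|+\max_{k<n}\Lambda^{-k}\|H_N^kv\|_\omega\Big).$$
Let $n$ be the smallest integer such that $2^{-n}e^{C_1\nu}\le\frac12$. Then $\nu\le n\le C\nu$ and
\begin{equation}\label{powers}
\|v\|\le2e^{C_1\nu}\max_{k<n}\Lambda^{-k}\|H_N^kv\|_\omega .
\end{equation}

\emph{Third step: observation on a time interval.} For $r\in[0,1]$, let $\Gamma(r)=\exp(-r\Lambda^{-1/3}H_N)v$. Its Taylor coefficients at $0$ are $q_k=(-\Lambda^{-1/3}H_N)^kv/k!$. For $m\ge n$,
$$\Big\|\Gamma(r)-\sum_{k<m}q_kr^k\Big\|\le\frac{\nu^m}{m!}\|v\|\le\Big(\frac{e\nu}m\Big)^m\|v\| .$$
Expanding in Legendre polynomials, one sees that the coefficients of a Hilbert-valued polynomial of degree less than $m$ are bounded by $C_2^m$ times its $L^2(0,1)$ norm, where $C_2$ is an absolute constant. For $k<n$ we also have
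$$\Lambda^{-k}\|H_N^kv\|_\omega=k!\,\nu^{-k}\|q_k\|_\omega\le(n/\nu)^n\|q_k\|_\omega .$$
Therefore \eqref{powers} gives, with $C_3$ independent of $m$,
$$\|v\|\le e^{C_3\nu}C_2^m\Big(\|\Gamma\|_{L^2((0,1)\times\omega)}+\Big(\frac{e\nu}m\Big)^m\|v\|\Big).$$
Choose $m=\lceil K_2\nu\rceil$, where $K_2\ge\max(e^2C_2,\,C_3+1)$ is a constant large enough that $m\ge n$. The coefficient of $\|v\|$ on the right is then at most $e^{C_3\nu-m}\le e^{-1}$, so that term can be absorbed. Returning to the variable $t=r\Lambda^{-1/3}$, we obtain \eqref{cost}. This completes the proof of Proposition~\ref{prop:cost}. $\Box$

\subsection{Proof of the positive statement of Theorem \ref{thm:obs}}\label{sub:pos}

Let $g(t)=e^{-tH_N}g_0$ and $\theta\in(0,1]$. Set $K=4(C_0+2)$ and $\Lambda=(K/\theta)^3$, so that $\Lambda^{-1/3}\le\theta/2$. Let $\Pi$ be the orthogonal projection onto $E_N(\Lambda)$. For $t\ge\theta/2$, dissipation gives
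$$\|(1-\Pi)g(t)\|^2\le e^{-\Lambda\theta}\|g_0\|^2 .$$
Applying \eqref{cost} to $\Pi g(\theta/2)$, we get
$$\|g(\theta)\|^2\le\|g(\theta/2)\|^2\le2e^{C_0K^2/\theta^2}\int_0^\theta\|g\|_\omega^2\,dt+3e^{(C_0K^2-K^3)/\theta^2}\|g_0\|^2 .$$
With $\beta=(C_0+2)K^2=K^3/4$, this implies
$$e^{-\beta/\theta^2}\|g(\theta)\|^2-e^{-4\beta/\theta^2}\|g(0)\|^2\le\int_0^\theta\|g\|_\omega^2\,dt .$$
Let $T\le1$ and $t_j=2^{-j}T$. On the interval $(t_{j+1},t_j)$, whose length is $t_{j+1}$, the last inequality reads
$$e^{-\beta/t_{j+1}^2}\|g(t_j)\|^2-e^{-\beta/t_{j+2}^2}\|g(t_{j+1})\|^2\le\int_{t_{j+1}}^{t_j}\|g\|_\omega^2\,dt .$$
Summing over $j\ge0$ gives $K_N(T,\omega)\le e^{4\beta/T^2}$. $\Box$

\subsection{Proof of the negative statement of Theorem \ref{thm:obs}}\label{sub:neg}

Take $A$, $\lambda$, $c$ and $V_2$ from Theorem~\ref{thm:gauss}, with $V_2$ normalized in $L^2(\R^2\times\T)$. If $d>3$, complete $A$ by an identity block. With $x'=(x_1,x_2)$, define
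$$v_N(x)=\sum_{m\in\Z^2}V_2\big(N(x'+m),Nx_3\big).$$
By interior elliptic estimates, the series converges with all its derivatives. It defines a function on $\T^d$ that satisfies
$$H_Nv_N=\lambda N^2v_N .$$

On the fundamental domain where $x'\in[-\frac12,\frac12]^2$, the term $m=0$ has $L^2$ norm $(1+o(1))/N$, and the sum of the other terms is $O(e^{-cN^2/4})$. Hence $\|v_N\|\ge1/(2N)$ for large $N$.

On $\omega$ we have $|x'+m|\ge\delta$ for every $m$, so
$$|v_N(x)|\le Ce^{-c\delta^2N^2}\sum_{m\in\Z^2}e^{-c(|x'+m|^2-\delta^2)}\le C'e^{-c\delta^2N^2}.$$
We test the observability inequality on the solution $e^{-\lambda N^2t}v_N$. For large $N$ it gives
$$\frac{e^{-2\lambda N^2T}}{4N^2}\le K_N(T,\omega)\,T\,C'^2e^{-2c\delta^2N^2}.$$
This proves the second statement of Theorem~\ref{thm:obs}. The second statement of Theorem~\ref{thm:main} follows with $c_*=c/\lambda$. $\Box$

\section{Conclusion and open problems}\label{sec:ccl}

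We have shown that a smooth real periodic elliptic operator can have eigenvalues in a waveguide. We have also shown that, on the torus, the uniform null controllability of the heat equation with rapidly oscillating coefficients
\begin{itemize}
\item holds in any time when $d\le2$;
\item holds in any time and any dimension for isotropic media;
\item can fail in small time for smooth anisotropic media when $d\ge3$.
\end{itemize}
Several questions remain. The first is whether a smooth periodic operator can have an eigenvalue in $L^2(\R^d)$; this would require a band that is flat in the third quasimomentum as well. For Dirichlet waveguides our example has dimension four, and dimension three is open. We do not know whether uniform null controllability always holds in large time, as it does for the Grushin equation with $\gamma=1$, or whether it can fail for all times, as for $\gamma>1$. Finally, the control problem in a bounded domain, where boundary layers appear, is not covered by our arguments.

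\end{document}
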